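\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand\RR{{\mathbb R}}
\newcommand\NN{{\mathbb N}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\PP{{\mathbb P}}
\newcommand\EE{{\mathbb E}}
\newcommand\cS{{\mathcal S}}
\newcommand\av[1]{\left\langle #1\right\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{Ornstein's theorem for nonunimodular amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ornstein theory, Poisson processes, modular function, entropy, joinings, self-similar processes}

\begin{abstract}
The nontrivial factors of the Poisson flow on the real line are Bernoulli flows, and they are classified by entropy. Ornstein and Weiss extended this theory to a large class of unimodular amenable groups. We treat the nonunimodular case, where the entropy invariant turns out to disappear: every essentially free factor of the Poisson action of a nonunimodular amenable Lie group is isomorphic to the Poisson action. For an arbitrary nonunimodular amenable second countable group we show that the factors of the Poisson action are precisely its direct factors, and that weak isomorphism with the Poisson action implies isomorphism. A group acting on a tree shows that the first statement does not extend to this generality.
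\end{abstract}

\maketitle

\section*{Introduction}

Our subject is the isomorphism problem for probability preserving actions of locally compact groups. Ornstein proved that Bernoulli shifts and Bernoulli flows are classified by entropy, and that their nontrivial factors are again Bernoulli \cite{Or}. Ornstein and Weiss \cite{OW} carried the theory over to a large class of amenable groups, with the Poisson process playing the part of the Bernoulli shift of infinite entropy.

Their theory assumes that the group is unimodular. So does the entropy theory for cross-sections in \cite{Av}, and recent work such as \cite{DTW} concerns countable groups. The closest result we know that allows nonunimodular groups is due to Wilkens \cite{Wi}, following \cite{SW}: over a nondiscrete, noncompact group, Poisson processes of all intensities are isomorphic. This concerns the Poisson processes themselves and not their factors. What becomes of Ornstein's theorem for nonunimodular amenable groups has, to our knowledge, remained open, even for the affine group of the line. This is the problem we solve.

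The guiding idea is taken from F\"uhr's work on admissible vectors \cite{Fu}. For a unimodular group, an invariant subspace of ${\rm L}^2(G)$ has an admissible vector only if its total Plancherel measure is finite. F\"uhr showed that nonunimodular groups have no such obstruction. He cuts the group into the layers $\{c^n\le\Delta^{-1/2}<c^{n+1}\}$ of the modular function $\Delta$, and he stores an orthonormal system in remote layers, where its cost decays geometrically. We use the same device with entropy in place of Plancherel measure. Its simplest instance is the following.

\begin{ex}\label{toy}
Let $\mu$ be a left Haar measure on $G$. Let $\Pi_t$ be the Poisson process of intensity $t\mu$, whose points carry independent uniform marks in $[0,1]$. The group acts on it by left translation. We call $\Pi=\Pi_1$ the {\bf Poisson action}.

Suppose that $\Delta(\theta)>1$. Right translation by $\theta$ commutes with the action and divides the intensity by $\Delta(\theta)$. Hence $\Pi_{\Delta(\theta)^j}\cong\Pi$ for all $j\in\ZZ$. Every $t>0$ is the sum of an infinite series of integer powers of $\Delta(\theta)$. Splitting the interval of marks accordingly gives
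\[ \Pi_t\cong\Pi^{\NN}\cong\Pi\qquad(t>0). \]
Thus a shift along the modular function makes room for any amount of independent randomness.
\end{ex}

For $G=\RR$ the Poisson action has free factors of every positive entropy, and these are pairwise nonisomorphic. Our main result is that nothing of this classification survives the loss of unimodularity.

\begin{thm}\label{main}
Let $G$ be a nonunimodular amenable Lie group. Then every essentially free factor of $\Pi$ is isomorphic to $\Pi$.
\end{thm}

The group need not be connected. For the affine group, freeness is automatic.

\begin{cor}\label{affine}
Let $G$ be the group of maps $t\mapsto at+b$ with $a>0$. Then every nontrivial factor of $\Pi$ is isomorphic to $\Pi$.
\end{cor}

\begin{proof}
A nontrivial factor $X$ is mixing and has no atoms. Let $N$ be the translation subgroup and $G_x$ the stabilizer of $x$. By mixing, the points fixed by $N$ form a null set. The points with $G_x\cap N=c(x)\ZZ$, $c(x)>0$, form a null set by Poincar\'e recurrence, because a dilation by $a$ multiplies $c$ by $a$. If $G_x$ is nontrivial and meets $N$ trivially, then it is abelian and fixes a unique point $p(x)\in\RR$. The map $p$ is equivariant, and $\RR$ has no nonzero finite translation invariant measure. So these points form a null set too, and Theorem \ref{main} applies.
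\end{proof}

For instance, Brownian motion, the Rosenblatt process and the Cauchy process are isomorphic through maps that respect both time shifts and scaling; see Section 4. For general groups we obtain the following.

\begin{thm}\label{general}
Let $G$ be nonunimodular and amenable, and let $X$ be a probability preserving action of $G$.
\begin{enumerate}
\item[(i)] $X$ is a factor of $\Pi$ iff $X\times\Pi\cong\Pi$.
\item[(ii)] If $X$ and $\Pi$ are factors of each other, then $X\cong\Pi$.
\end{enumerate}
\end{thm}

One might expect freeness to be enough in (ii) for every group. It is not. The counting argument below is the one behind Vershik's nonstandard filtrations \cite{Ve}.

\begin{prop}\label{tree}
Let $G$ be the group of automorphisms of the $3$-regular tree that fix a given end; it is amenable and nonunimodular \cite{CKW}. Then $\Pi$ has an essentially free factor which does not have $\Pi$ as a factor.
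\end{prop}

\begin{proof}
Each vertex has a parent and two children, and the vertex set is $G/U$ with $U$ compact and open. By forgetting positions inside the cosets of $U$, we see that $\Pi\cong\Pi^{\NN}$ factors onto independent uniform labels on the vertices. Comparing the labels of siblings gives a factor $X$, in which the children of each vertex are ordered independently and uniformly.

The {\em address} $a(v)\in\{0,1\}^{\NN}$ records which child $v$ is, which child its parent is, and so on. An automorphism that preserves the ordering and the generations fixes some ancestral ray, hence everything. One that preserves the ordering and shifts the generations forces the addresses to be eventually periodic. So $X$ is essentially free.

Suppose that $\Pi$ is a factor of $X$. Then $X$ factors onto independent uniform labels $\eta_v\in\{1,\dots,64\}$. Two orderings lie in the same orbit of the stabilizer of $v$ iff they give $v$ the same address. Hence $\eta_v=F(a(v))$ for some $F$. Choose $k\ge1$ and a function of the first $k$ digits which differs from $F$ with probability at most $1/8$.

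Take two siblings, and match their $n=2^k$ descendants in generation $k$ according to the first $k$ digits of the address. The expected fraction of matched pairs with different labels is at most $1/4$. So, with probability at least $1/2$, some isomorphism of the two subtrees of depth $k$ preserves the labels of at least half the leaves. But there are fewer than $2^n$ such isomorphisms. For independent labels this event therefore has probability at most $2^n\cdot2^n\cdot64^{-n/2}\le1/4$, a contradiction.
\end{proof}

Apart from the idea of \cite{Fu}, we borrow the category argument for joinings from Burton and Rothstein (see \cite{BKS}), the sequential coupling from Marton \cite{Ma}, and entropy with a random past from Kieffer \cite{Ki}. Computing entropy along a hyperfinite relation goes back to Rudolph and Weiss \cite{RW}. The absorption property in Section 2 is modelled on McDuff's criterion for factors \cite{Mc}.

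We close the introduction with some conventions. The group $G$ is locally compact, second countable, amenable and nonunimodular. We have $\mu(Eg)=\Delta(g)\mu(E)$, and we put $w=1/\Delta$. A {\em system} is a probability preserving action of $G$ on a standard probability space. The same letter denotes a system and a random point of it. Factor maps and conditional measures are taken to be strictly equivariant on invariant conull sets. Shannon entropy, with natural logarithms, is denoted by $H$.

\section{Entropy theory}

In this section we set up an entropy that is adapted to the modular function. We then show that processes of nearly maximal entropy can be corrected to independent ones.

Fix a proper left invariant metric on $G$. A nonempty locally finite set $Y\subset G$ divides $G$ into Voronoi cells; ties at $g$ are broken by a fixed Borel order on the elements $g^{-1}y$. Fix a Borel map $s\mapsto\pi_s$ taking Lebesgue measure on $[0,1]$ to the law of $\Pi$. Given marks $u=(u_y)_{y\in Y}$, let $\Phi(Y,u)$ be the configuration that agrees with $y\pi_{u_y}$ over the cell of $y$. The map $\Phi$ is equivariant. If the marks are independent and uniform conditionally on a $\sigma$-algebra that determines $Y$, then $\Phi(Y,u)$ is a copy of $\Pi$ independent of that $\sigma$-algebra.

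Let $Z$ be a copy of $\Pi_\iota$, for some $\iota>0$. Its points are called {\bf sites}. We split the mark of each site into two independent uniform variables, its first and second mark. A {\bf process} is an equivariant family $\alpha=(\alpha_z)_{z\in Z}$, defined on a system having $Z$ as a factor. We write $\alpha_W=(\alpha_z)_{z\in W}$. {\em All entropies of processes are conditional on $Z$.} The average of a real process is
\[ \av{\varphi}=\frac1{\iota\mu(E)}\,\EE\sum_{z\in Z\cap E}\varphi_z\qquad(0<\mu(E)<\infty). \]
It does not depend on $E$. Two processes {\em differ with density} $\delta$ if the indicator that they differ has average $\delta$.

A {\bf uniform marking} is a process whose coordinates are, given $Z$, independent and uniform on $[0,1]$. It is {\em fresh} if it is also independent, given $Z$, of everything constructed before. We pass to extensions carrying fresh markings without comment. Note that $Z$ together with countably many fresh markings is isomorphic to $\Pi$. If a copy of $\Pi$ is independent of $Z$, then some extension carries a uniform marking $u$ with $\Phi(Z,u)=\Pi$: take the relatively independent joining over $(Z,\Pi)$.

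For an equivariant function $T\ge0$ on pairs of sites we have the mass transport formula
\[ \Big\langle\sum_xT(z,x)\Big\rangle=\Big\langle\sum_xT(x,z)\frac{w(x)}{w(z)}\Big\rangle . \]
Indeed, the intensity measure of $\sum T(x,y)\delta_{(x,x^{-1}y)}$ has the form $\mu\otimes\kappa$, and both sides equal $\kappa(G)/\iota$. Suppose that $Z$ is equivariantly partitioned into finite classes. Let $C$ be the class of $z$, and put $w(C)=\sum_{x\in C}w(x)$. Taking $T(z,x)=1_C(x)\varphi_zw(x)/w(C)$ gives
\begin{equation}\label{mtp}
 \av{\varphi}=\Big\langle\frac1{w(C)}\sum_{x\in C}w(x)\varphi_x\Big\rangle .
\end{equation}

\begin{lemma}\label{hyper}
There are equivariant partitions $\cS_1,\cS_2,\dots$ of $Z$ into finite classes, each coarser than the one before, such that almost surely any two sites eventually lie in one class. They do not depend on the second marks.
\end{lemma}

\begin{proof}
Discard the second marks. Moving the origin to another site defines a countable Borel equivalence relation on configurations with a site at the identity. Since the marks are distinct, the class of a configuration is identified with its set of sites. By mass transport the Palm measure is quasi-invariant.

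Let $f_n$ be probability densities on $G$ with $\|f_n(g\,\cdot)-f_n\|_1\to0$ for all $g$. Let $p_n(x,y)$ be the integral of $f_n(x^{-1}\cdot)$ over the cell of $y$. These are equivariant probability vectors, and $\|p_n(x,\cdot)-p_n(x',\cdot)\|_1\to0$ for all sites $x,x'$. Thus the relation is amenable. By \cite{CFW}, an amenable nonsingular countable relation is, off a null set, an increasing union of finite Borel relations.
\end{proof}

Write $x\prec z$ if $w(x)>w(z)$, breaking ties by the first marks. For a process $\alpha$ with values in a finite set, put
\[ h(\alpha)=\av{H(\alpha_z\mid\alpha_x:x\prec z)} . \]

\begin{lemma}\label{formula}
Let $C$ denote the $\cS_n$-class of $z$. Then
\[ h(\alpha)=\lim_{n\to\infty}\Big\langle\frac1{w(C)}\int_0^\infty H(\alpha_{C\cap\{w>t\}})\,dt\Big\rangle . \]
Consequently $h$ is monotone and submodular under joining processes. Moreover, if $\varphi$ is a bounded process determined by $Z$, and $H(\alpha_W)\ge\sum_{z\in W}\varphi_z$ for all finite $W\subset Z$, then $h(\alpha)\ge\av{\varphi}$.
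\end{lemma}

\begin{proof}
By martingale convergence, $H(\alpha_z\mid\alpha_x:x\prec z,\,x\in C)$ decreases to $H(\alpha_z\mid\alpha_x:x\prec z)$. Apply \eqref{mtp} to the former and write $w(x)=\int_0^\infty1_{\{w(x)>t\}}dt$. The set $C\cap\{w>t\}$ is an initial segment of $C$, so the chain rule gives the formula. The other statements follow from it and \eqref{mtp}.
\end{proof}

\begin{lemma}\label{correct}
Let $<$ be any equivariant linear order of the sites that is determined by $Z$. Let $\alpha$ take values in a finite set $A$, and put
\[ k_z=\log|A|-H(\alpha_z\mid\alpha_x:x<z). \]
Then there is a process $\alpha'$, a function of $Z$, $\alpha$ and a fresh marking, whose coordinates are independent and uniform on $A$ given $Z$, and which satisfies $\PP(\alpha'_z\ne\alpha_z\mid Z)\le\sqrt{k_z}$.
\end{lemma}

\begin{proof}
Let $\nu_z$ be the conditional law of $\alpha_z$ given $Z$ and $(\alpha_x)_{x<z}$. Use the fresh mark at $z$ to produce $\alpha'_z$ from $\alpha_z$ by a maximal coupling of $\nu_z$ with the uniform law. Conditionally on $Z$ and on the values of $\alpha$ and of the fresh marking at all $x<z$, the variable $\alpha'_z$ is uniform. These data determine $\alpha'_x$ for $x<z$. Hence every finite set of coordinates of $\alpha'$ is independent and uniform. The estimate follows from the inequalities of Pinsker and Jensen.
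\end{proof}

The next lemma says that among many nearly independent processes, one is nearly independent of a given marking. We write $[u]_n$ for the process formed by the first $n$ binary digits of $u$.

\begin{lemma}\label{select}
Let $u$ be a uniform marking and $n\in\NN$. Let $\gamma^1,\dots,\gamma^q$ be processes with values in $\{0,1\}^\ell$ such that
\[ h(\gamma^1,\dots,\gamma^q)\ge q(\ell\log2-\eta). \]
Then there are an index $k$ and uniform markings $u',v'$, independent given $Z$, such that $([u']_n,[v']_\ell)$ and $([u]_n,\gamma^k)$ differ with density at most $(\eta+n/q)^{1/2}$.
\end{lemma}

\begin{proof}
Put $\sigma=[u]_n$, so that $h(\sigma)=n\log2$. By Lemma \ref{formula},
\[ h(\gamma^1,\dots,\gamma^q)\le h(\sigma,\gamma^1,\dots,\gamma^q)\le h(\sigma)+\sum_{k=1}^q\big(h(\sigma,\gamma^k)-h(\sigma)\big). \]
So $h(\sigma,\gamma^k)\ge(n+\ell)\log2-\eta-n/q$ for some $k$. Apply Lemma \ref{correct} to $(\sigma,\gamma^k)$ and the order $\prec$, and append fresh digits to both components.
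\end{proof}

\begin{lemma}\label{cont}
Let $F(Z,u)$ be a Borel function with values in a separable metric space, and let $\epsilon>0$. There are $n$ and $\delta>0$ with the following property. If $u,u'$ are uniform markings and $[u]_n,[u']_n$ differ with density at most $\delta$, then $F(Z,u)$ and $F(Z,u')$ are within distance $\epsilon$ with probability at least $1-\epsilon$.
\end{lemma}

\begin{proof}
Approximate $F$ in probability by a function of $Z$ and of $[u]_n$ on $Z\cap E$, with $E$ compact. The approximation is equally good for $u'$. The digits differ somewhere in $Z\cap E$ with probability at most $\delta\iota\mu(E)$.
\end{proof}

\section{Proof of Theorem \ref{general}}

The joinings of two systems form a compact metrizable space under the weak topology, in which $\lambda\mapsto\int f\otimes g\,d\lambda$ is continuous for all square integrable $f,g$. We first show that an independent copy of $\Pi$ suffices to simulate any joining with $\Pi$. Here the layers of the modular function enter: what is stored above a layer is geometrically small compared with the capacity below it.

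\begin{prop}\label{simulate}
Let $X$ be any system. The laws of the pairs $(X,\phi(X,\Pi))$, where $\phi:X\times\Pi\to\Pi$ is a factor map, are dense in the joinings of $X$ and $\Pi$.
\end{prop}

\begin{proof}
Let $(X,\Pi)$ be distributed according to a joining $\lambda$. Take $Z$ independent of this pair, and a uniform marking $u$ with $\Phi(Z,u)=\Pi$. Fix finitely many bounded test functions $f(X)$, $g(\Pi)$, and an accuracy.

Choose a Borel map $\xi$ from $X$ to a finite set $A$, an integer $\ell$ and a compact set $E$, and put $\alpha_z=\xi(z^{-1}X)$ and $\beta=[u]_\ell$. We can make these choices so that, to the given accuracy in ${\rm L}^2$, each $f(X)$ is a bounded function of $(Z,\alpha_{Z\cap E})$ and each $g(\Pi)$ is a bounded function of $(Z,\beta_{Z\cap E})$.

It suffices to build from $Z$, $\alpha$ and fresh markings a process $\beta''$, with independent uniform coordinates given $Z$, such that the laws of $(Z,(\alpha,\beta'')_{Z\cap E})$ and $(Z,(\alpha,\beta)_{Z\cap E})$ are as close in total variation as we please. For then we append fresh digits to $\beta''$ to get a uniform marking $u''$, and take $\phi=\Phi(Z,u'')$. This is a function of $X$ and of an independent system isomorphic to $\Pi$.

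{\em Slabs.} Let $0<M<L$ and $n\in\NN$. Call the classes of $\cS_n$ {\em columns}. In each column, cut the axis of $\log w$ into intervals of length $L$. The offset of the cut, relative to the $\prec$-first site of the column, is chosen uniformly by means of the second mark of that site. This divides the columns into {\em slabs}. Let $s(z)$ be the left endpoint of the interval containing $\log w(z)$. Call $z$ {\em deep} if $\log w(z)\le s(z)+L-M$. The other sites have density $M/L$.

Almost surely distinct slabs have distinct values of $s$. Order the sites by decreasing $s$, and by $\prec$ within a slab. Call this order $<$.

On each slab $b$, independently, sample $\beta'_b$ from the conditional law of $\beta_b$ given $Z$ and $\alpha_b$. Given $Z$, the pair $(\alpha_b,\beta'_b)$ has the law of $(\alpha_b,\beta_b)$. In particular $\beta'_b$ is uniform. The set $Z\cap E$ lies in a single slab with probability tending to $1$ as $L,n\to\infty$. So it remains to correct $\beta'$ on a set of small density.

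{\em The entropy estimate.} Let $k_z$ be as in Lemma \ref{correct}, for $\beta'$ and $<$. For $N\ge n$ define $k_z^N$ in the same way, but condition only on sites in the $\cS_N$-class of $z$. Then $0\le k^N_z\uparrow k_z$. Also put
\[ \delta_n(z)=H(\alpha_z\mid\alpha_x:x\prec z,\ x\text{ in the column of }z)-H(\alpha_z\mid\alpha_x:x\prec z). \]
Then $\delta_n\ge0$, and $\av{\delta_n}\to0$ by martingale convergence.

Fix a class $D$ of $\cS_N$ and $r\in\RR$. The set $W=\{z\in D:s(z)>r\}$ is a union of slabs and an initial segment of $(D,<)$. Therefore
\begin{equation}\label{dp}
 \sum_{z\in W}k_z^N=\sum_{b\subset W}H(\beta'_b)-H(\beta'_W)\le\sum_{b\subset W}H(\alpha_b)-H(\alpha_W).
\end{equation}
The inequality is data processing. Each side is the relative entropy of a joint law with respect to the product of its slab marginals, and $\beta'$ arises from $\alpha$ by a product of channels.

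For a column $C$, every site of $W\cap C$ outside the lowest slab of $W\cap C$ has $s(z)>r+L$. Hence
\[ \sum_{b\subset W\cap C}H(\alpha_b)\le H(\alpha_{W\cap C})+\log|A|\cdot\#\{z\in W\cap C:s(z)>r+L\}. \]
Moreover $W\cap C$ is an initial segment of $(C,\prec)$. Expanding both $H(\alpha_{W\cap C})$ and $H(\alpha_W)$ by the chain rule along $\prec$, we get
\[ \sum_CH(\alpha_{W\cap C})-H(\alpha_W)\le\sum_{z\in W}\delta_n(z). \]
Insert these two bounds in \eqref{dp} and integrate against $e^r\,dr$. The result is
\[ \sum_{z\in D}e^{s(z)}k_z^N\le\sum_{z\in D}e^{s(z)}\big(\delta_n(z)+e^{-L}\log|A|\big). \]
Now $e^{s(z)}\le w(z)$ for all sites, and $e^{s(z)}\ge e^{M-L}w(z)$ for deep ones. Divide by $w(D)$, apply \eqref{mtp}, and let $N\to\infty$. We obtain
\[ \av{k_z1_{\{z\text{ deep}\}}}\le e^L\av{\delta_n}+e^{-M}\log|A| . \]
So Lemma \ref{correct} gives a process $\beta''$ which differs from $\beta'$ with density at most
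\[ M/L+\big(e^L\av{\delta_n}+e^{-M}\log|A|\big)^{1/2}. \]
This is arbitrarily small if we choose first $M$, then $L$, and then $n$ large.
\end{proof}

Call a system $X$ {\bf absorbing} if there is a sequence of joinings of $X$ with the product system $X'\times\Pi'$, where $X'$ and $\Pi'$ are copies of $X$ and $\Pi$, along which
\[ \|f(X)-f(X')\|_2\to0,\qquad\big\|g(\Pi')-\EE[g(\Pi')\mid X]\big\|_2\to0 \]
for all square integrable $f$ and $g$. By separability it is enough to achieve this, up to any $\epsilon>0$, for any finite collection of bounded $f$ and $g$.

Every system of the form $X\times\Pi$ is absorbing. To see this, write it as $X\times\Pi^{\NN}$, let $\Pi'$ be the $k$th copy of $\Pi$, keep the other coordinates in their order, and let $k\to\infty$. In particular $\Pi$ is absorbing.

\begin{prop}\label{baire}
An absorbing factor of $\Pi$ is isomorphic to $\Pi$.
\end{prop}

\begin{proof}
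For a joining $\lambda$ of $X$ and $\Pi$ and for $g\in{\rm L}^2(\Pi)$, put
\[ d_g(\lambda)=\|g\|_2^2-\|\EE_\lambda[g\mid X]\|_2^2 . \]
This function of $\lambda$ is upper semicontinuous. The joinings under which $\Pi$ is a function of $X$ are the intersection of countably many open sets $\{d_g<\epsilon\}$.

Suppose that $X$ is absorbing. We claim that these open sets are dense. Let $\phi:X\times\Pi\to\Pi$ be a factor map. Along the sequence in the definition, the laws of $(X,\phi(X',\Pi'))$ are joinings of $X$ and $\Pi$, and they converge to the joining that $\phi$ defines in Proposition \ref{simulate}. Approximating $g\circ\phi$ by finite sums of bounded products $f_i(X')g_i(\Pi')$ shows that $d_g\to0$ along this sequence. So the claim follows from Proposition \ref{simulate}. By Baire's theorem, $\Pi$ is a function of $X$ under a dense $G_\delta$ set of joinings.

Suppose now that $X=\psi(\Pi_*)$, where $\Pi_*$ is a copy of $\Pi$. Any joining of $X$ and $\Pi$ lifts to a joining of $\Pi_*$ and $\Pi$. Since $\Pi$ is absorbing, the lift is a limit of joinings under which $\Pi_*$ is a function of $\Pi$. Applying $\psi$, we find that $X$ is a function of $\Pi$ under a dense set of joinings. This set is a $G_\delta$, as above. A joining in the intersection of the two sets is an isomorphism.
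\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
(i) If $X$ is a factor of $\Pi$, then $X\times\Pi$ is an absorbing factor of $\Pi\times\Pi\cong\Pi$, and Proposition \ref{baire} applies. The converse is trivial.

(ii) Write $X=\psi(\Pi)$. We show that $X$ is absorbing. By Example \ref{toy}, $X$ has independent factors $\Pi^1,\Pi^2,\dots$, each a copy of $\Pi$. Take $Z$ independent of $\Pi$, and uniform markings with $\Phi(Z,u)=\Pi$ and $\Phi(Z,v^k)=\Pi^k$. We choose the $v^k$ relatively independently, so that they are independent of one another given $Z$. Then
\[ h([v^1]_n,\dots,[v^q]_n)=qn\log2 . \]
By Lemma \ref{select} there are $k$ and independent uniform markings $u',v'$ whose first $n$ digits differ from those of $u,v^k$ with density at most $(n/q)^{1/2}$.

Put $X'=\psi(\Phi(Z,u'))$ and $\Pi'=\Phi(Z,v')$. These are independent copies of $X$ and $\Pi$. Choose first $n$ and then $q$ large. By Lemma \ref{cont}, for finitely many given bounded $f$ and $g$, the variable $f(X')$ is close to $f(X)$ and $g(\Pi')$ is close to $g(\Pi^k)$. The last variable is a function of $X$.
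\end{proof}

\section{Proof of Theorem \ref{main}}

In this section $G$ is a Lie group and $X=\psi(\Pi)$ is essentially free. By Proposition \ref{baire} we must show that $X$ is absorbing. We no longer have independent Poisson factors of $X$ to choose from. Instead, each point of a cross-section will read its own supply of bits from a remote layer of the modular function.

By \cite{Ke}, a Borel action of $G$ has a Borel set $Y_0$ meeting every orbit, for which some identity neighborhood $V$ satisfies $Vx\cap Y_0=\{x\}$ for all $x\in Y_0$. Put
\[ Y=Y(X)=\{g\in G:g^{-1}X\in Y_0\}. \]
This is a nonempty equivariant subset of $G$. Fix a compact symmetric identity neighborhood $K$ with $K^2\subset V$. By freeness, the sets $yK$, $y\in Y$, are pairwise disjoint.

Let $Z$ be independent of $\Pi$, of any intensity $\iota$. For $y\in Y$ let $z(y)$ be the site in $yK$ with the smallest first mark, if $yK$ contains a site. The map $y\mapsto z(y)$ is injective where it is defined. The sites $z(y)$ are called {\em selected}.

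\begin{lemma}\label{bits}
Let $\ell\in\NN$ and $\eta>0$. For every sufficiently large integer $M$, with $m=\ell M^2$, there are words $b_y\in\{0,1\}^m$, $y\in Y$, depending equivariantly on $X$ alone, with the following property. Put $\gamma_{z(y)}=b_y$, and let $\gamma_z$ consist of fresh fair bits at the other sites. Then
\[ h(\gamma)\ge m(\log2-\eta). \]
\end{lemma}

\begin{proof}
{\em A local observable.} The system $X$ is nontrivial and mixing, so it has no atoms. Choose a Borel function $f:X\to\{0,1\}$ of mean $1/2$, and let $0<\delta<1/4$. There is a $\{0,1\}$-valued function $f'$ with $\PP(f'(\Pi)\ne f(X))\le\delta$ which depends only on the numbers of points in finitely many boxes $E\times I$. Here the sets $E$ lie in a compact set $K_0$ and have $\mu$-null boundaries. Almost surely $f'(g^{-1}\Pi)=f'(\Pi)$ for all $g$ near the identity. So there are a relatively compact identity neighborhood $U$ and a Borel set $\mathcal B$ of configurations, with $\PP(\Pi\in\mathcal B)\le2\delta$, such that
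\begin{equation}\label{robust}
 f'(g^{-1}\pi)=f(\psi(\pi))\qquad(g\in U,\ \pi\notin\mathcal B).
\end{equation}
Let $K_1$ be a compact symmetric set containing $UK_0K_0^{-1}U^{-1}$. Fix $\theta$ with $\Delta(\theta)>1$. The constants implicit in $O(M)$ below depend on these choices, but not on $M$.

{\em Sample points.} Join distinct $y,y'\in Y$ if $y^{-1}y'\in K\theta^MK_1\theta^{-M}K$. The measure of the powers of a compact set grows at most exponentially, and the sets $yK$ are disjoint. So this graph has degrees at most $e^{O(M)}$. By freeness it comes from a Borel graph on $Y_0$. A Borel graph with degrees at most $d$ has a proper Borel coloring with $d+1$ colors \cite{KST}. We obtain a proper equivariant coloring $c(y)$ with $e^{O(M)}$ colors, determined by $X$.

For each color $c$ and each $1\le i\le m$ choose $k_{c,i}\in K$. Define
\[ p_{y,i}=y\,k_{c(y),i}\,\theta^M,\qquad b_{y,i}=f(p_{y,i}^{-1}X). \]
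Call $(y,i)$ {\em crowded} if $p_{y',i'}\in p_{y,i}K_1$ for some $(y',i')\ne(y,i)$. Call it {\em bad} if $p_{y,i}^{-1}\Pi\in\mathcal B$. Let $N_z$ and $R_z$ be the numbers of crowded and of bad pairs $(y,i)$ with $z(y)=z$. Both vanish at unselected sites.

For the moment let the $k_{c,i}$ be independent and uniform in $K$. Fix $X$ and $(y,i)$, and condition on $k=k_{c(y),i}$. Another pair with the same color and the same index cannot crowd $(y,i)$, because the coloring is proper. Any other pair $(y',i')$ does so only if
\[ y'k_{c(y'),i'}\in yk\,\theta^MK_1\theta^{-M}. \]
The set on the right has measure $\Delta(\theta)^{-M}\mu(K_1)$, and the sets $y'K$ are disjoint. Summing over $y'$ and $i'$, we see that $(y,i)$ is crowded with probability at most $m\Delta(\theta)^{-M}\mu(K_1)/\mu(K)$.

Next, if $z=z(y)$ then $yK\subset zK^2$. So the mean of $R_z/m$ over the $k_{c,i}$ is at most
\[ \frac1{\mu(K)}\int_{zK^2}1_{\mathcal B}\big((g\theta^M)^{-1}\Pi\big)\,d\mu(g). \]
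Given $Z$, this has expectation at most $2\delta\mu(K^2)/\mu(K)$. We can therefore fix the $k_{c,i}$ so that
\begin{equation}\label{small}
 \frac{\av{N}+\av{R}}m\le\frac{m\Delta(\theta)^{-M}\mu(K_1)+2\delta\mu(K^2)}{\mu(K)} .
\end{equation}

{\em Rounding.} The positions $p_{y,i}$ depend on $\Pi$, and we have to bound the information they carry. Put
\[ U_M=\bigcap_{k\in K}(k\theta^M)U(k\theta^M)^{-1}. \]
We have $\|{\rm Ad}(k\theta^M)^{-1}\|\le e^{O(M)}$ uniformly for $k\in K$. Hence $U_M$ contains the exponential of a ball of radius $e^{-O(M)}$ in the Lie algebra. So there is a finite set $\Lambda\subset G$ such that
\begin{equation}\label{net}
 \log|\Lambda|=O(M),\qquad xU_M\cap\Lambda\ne\emptyset\quad\text{for all }x\in K.
\end{equation}

For $z=z(y)$ let $a_z$ be the first element of $z^{-1}yU_M\cap\Lambda$ in a fixed enumeration, and put $J_z=(a_z,c(y))$. At unselected sites put $J_z=*$. The process $J$ takes values in a set $\mathcal J$ with $\log|\mathcal J|=O(M)$. The rounded points
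\[ \hat p_{z,i}=z\,a_z\,k_{c(y),i}\,\theta^M\in p_{y,i}U \]
are determined by $z$ and $J_z$. Put $\hat\gamma_{z,i}=f'(\hat p_{z,i}^{-1}\Pi)$ at selected sites, and $\hat\gamma_z=\gamma_z$ elsewhere. By \eqref{robust}, the bits of $\gamma$ and $\hat\gamma$ differ only at bad pairs.

{\em Entropy.} Condition on $Z$, and let $W\subset Z$ be finite. A possible value $j$ of $J_W$ specifies the selected sites of $W$ and deterministic points $\hat p_{z,i}$. Let $n(j)$ be the number of these points whose window $\hat p_{z,i}K_0$ meets the window of another one. The values of $f'$ at the remaining points are independent of each other and of the fresh bits. Each takes a given value with probability at most $1/2+\delta$. Consequently, for every word $\omega$,
\[ \PP(J_W=j,\ \hat\gamma_W=\omega\mid Z)\le(1/2+\delta)^{m|W|-n(j)}. \]
By the choice of $K_1$ we have $n(J_W)\le\sum_{z\in W}N_z$. Also $-\log(1/2+\delta)\ge\log2-2\delta$. Therefore
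\[ H(J_W,\hat\gamma_W)\ge(\log2-2\delta)\sum_{z\in W}\big(m-\EE[N_z\mid Z]\big). \]
Let $H_2$ be the binary entropy function, and put $\epsilon_z=\frac1m\sum_i\PP(\gamma_{z,i}\ne\hat\gamma_{z,i}\mid Z)$. The pair $(J_W,\hat\gamma_W)$ is determined by $J_W$, by $\gamma_W$, and by the positions at which the bits differ. By subadditivity and the concavity of $H_2$,
\[ H(\gamma_W)\ge H(J_W,\hat\gamma_W)-\sum_{z\in W}\big(\log|\mathcal J|+mH_2(\epsilon_z)\big). \]
Lemma \ref{formula} and concavity now give
\[ \frac{h(\gamma)}m\ge(\log2-2\delta)\Big(1-\frac{\av N}m\Big)-\frac{O(M)}m-H_2(\av\epsilon),\qquad\av\epsilon\le\frac{\av R}m . \]
Since $m=\ell M^2$, both $M/m$ and $m\Delta(\theta)^{-M}$ tend to $0$. By \eqref{small}, the lemma follows on choosing first $\delta$ small and then $M$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix finitely many bounded functions $f$ on $X$ and $g$ on $\Pi$, and let $\epsilon>0$. Suppose that $v$ is a family of marks on $Y$ which are independent and uniform given $X$. Then there are $\ell$, a compact set $E$ and functions $\hat g$, with $|\hat g|\le\|g\|_\infty$, such that
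\begin{equation}\label{ghat}
 \big\|g(\Phi(Y,v))-\hat g\big(X,([v_y]_\ell)_{y\in Y\cap E}\big)\big\|_2<\epsilon .
\end{equation}
The cardinality of $Y\cap E$ is bounded. So we can choose the intensity $\iota$ such that, with probability at least $1-\epsilon$, the site $z(y)$ exists for all $y\in Y\cap E$.

Let $u$ be a uniform marking with $\Phi(Z,u)=\Pi$. For a family $\omega$ of words of length $\ell$ indexed by $Z\cap EK$, put
\[ \Psi_g(Z,u)(\omega)=\hat g\big(X,(\omega_{z(y)})_{y\in Y\cap E}\big), \]
or $0$ if one of these sites does not exist. Listing $Z\cap EK$ in the order $\prec$, we regard $\Psi_g(Z,u)$ as a point in a countable disjoint union of finite dimensional spaces with the supremum norm. Apply Lemma \ref{cont} to the tuple of all $f(X)$ and all $\Psi_g$. It provides $n$ and $\delta$, and we may assume that $\delta\iota\mu(EK)<\epsilon$.

Now apply Lemma \ref{bits}, with $\eta$ so small and $M$ so large that $\ell\eta+n/M^2<\delta^2$. Split each $b_y$ into $q=M^2$ words $b_y^k$ of length $\ell$, and split $\gamma$ into processes $\gamma^k$ in the same way. Lemma \ref{select} yields an index $k$ and independent uniform markings $u',v'$ such that $([u']_n,[v']_\ell)$ and $([u]_n,\gamma^k)$ differ with density less than $\delta$.

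Put $X'=\psi(\Phi(Z,u'))$ and $Y'=Y(X')$. Give each $y\in Y'$ the mark $v'_{z(y)}$, or a fresh mark if $z(y)$ does not exist. Since $y\mapsto z(y)$ is injective, these marks are independent and uniform given $(Z,u')$. Applying $\Phi$ to $Y'$ and these marks, we obtain a copy $\Pi'$ of $\Pi$ which is independent of $X'$.

By the choice of $n$ and $\delta$, each $f(X')$ is close to $f(X)$. Furthermore
\[ g(\Pi')\approx\Psi_g(Z,u')([v']_\ell)\approx\Psi_g(Z,u)([v']_\ell)\approx\Psi_g(Z,u)(\gamma^k)\approx\hat g\big(X,(b^k_y)_{y\in Y\cap E}\big). \]
The first step uses \eqref{ghat} and the choice of $\iota$. The second uses Lemma \ref{cont}, the third the bound $\delta\iota\mu(EK)<\epsilon$, and the last the choice of $\iota$ again. All the errors are $O(\sqrt\epsilon)$ in ${\rm L}^2$, with constants depending only on the bounds for the given functions. The last expression is a function of $X$. Hence $X$ is absorbing, and Proposition \ref{baire} completes the proof.
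\end{proof}

\section{Concluding remarks}

Corollary \ref{affine} has a concrete meaning for self-similar processes with stationary increments. Such a process, of index $\tau$, defines an action of the affine group: the map $t\mapsto at+b$ sends the path $x$ to
\[ t\mapsto a^\tau\big(x((t-b)/a)-x(-b/a)\big). \]
For a symmetric stable L\'evy process of exponent $\alpha<2$, the pairs (time, $|\text{jump}|^\alpha$) form a Poisson process whose intensity is a multiple of the left Haar measure $a^{-2}\,db\,da$. So this action is a factor of $\Pi$.

White noise on $G$ is also a factor of $\Pi$, since the Voronoi cells of $Z$ can be filled with independent white noises. A real admissible wavelet embeds ${\rm L}^2(\RR)$ equivariantly into ${\rm L}^2(G)$. Hence white noise on $\RR$ is a factor of $\Pi$ as well. So are fractional Brownian motion and the Hermite processes, among them the Rosenblatt process, because they are multiple Wiener integrals with homogeneous kernels. By Corollary \ref{affine}, all these actions of the affine group are isomorphic.

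The Lie structure was used only for the estimate \eqref{net}. It says that the position of a sample at depth $M$ is described by $O(M)$ bits, while the layer at that depth holds exponentially many independent samples. Theorem \ref{main} therefore holds for every nonunimodular amenable group that satisfies this estimate. In Proposition \ref{tree} the estimate fails, since ordering the descendants of a vertex takes as many bits as there are descendants. We have not determined the exact class of groups for which Theorem \ref{main} holds. We also make no claim about nonamenable groups, for which Lemma \ref{hyper} is unavailable.

\end{document}
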